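\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ec}{\mathcal{E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The range of validity of the Keller--Osserman estimate\\ for polyharmonic equations and systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the solutions $u:\Omega\subset\R^N\to\R^\ell$, with no sign condition, of
\[
(E)\qquad(-\Delta)^m u+|u|^{Q-1}u=0,\qquad Q>1 .
\]
We prove the Keller--Osserman estimate
\[
|u(x)|\le C\,d(x,\partial\Omega)^{-\frac{2m}{Q-1}}
\]
for all $Q$ below a new critical exponent $Q_c(N,m)$, larger than the Sobolev exponent and defined by an explicit angle condition. For $\ell\ge2$, the condition $Q<Q_c$ is necessary and sufficient for this estimate, for the regularity of weak solutions, and for the Liouville property. In the scalar case, all three properties fail in high dimension for every $m\ge3$ and every $Q>1$. There are then unbounded minimizers of the convex energy, and nontrivial bounded entire solutions. The estimate holds for all $Q$ when $N\le 2m+4$, and this dimension is optimal for large $m$, even in the scalar case. The same angle decides the removability of isolated singularities.

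\bigskip
\noindent\textbf{Mathematics Subject Classification (2020)} 35B45, 35B53, 35B65, 35J30, 35J48
\end{abstract}

\section{Introduction}

Let $\Omega$ be a domain of $\R^N$, $N\ge2$. This article deals with the problem with absorption
\[
(E)\qquad(-\Delta)^m u+f(u)=0,\qquad f(u)=|u|^{Q-1}u,
\]
where $m\ge1$ is an integer, $Q>1$, and $u$ takes its values in $\R^\ell$. Thus $\ell=1$ is the scalar equation, and $\ell=2$ is the equation for a complex function. A \emph{weak solution} is a function $u\in H^m_{loc}\cap L^{Q+1}_{loc}$ which satisfies $(E)$ in the sense of distributions. Equivalently, it is a local minimizer of the strictly convex energy
\[
\int\frac12|\nabla^mu|^2+\frac{|u|^{Q+1}}{Q+1}.
\]
Locally bounded weak solutions are of class $C^{2m}$. The equation is invariant under $u\mapsto u_\lambda$, where
\[
u_\lambda(x)=\lambda^\gamma u(\lambda x),\qquad\gamma=\frac{2m}{Q-1}.
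\]
We ask when the following properties hold.
\begin{itemize}
\item[(KO)] There is $C=C(N,m,Q,\ell)$ such that every weak solution, in every domain $\Omega$, satisfies $|u(x)|\le C\,d(x,\partial\Omega)^{-\gamma}$.
\item[(R)] Every weak solution is locally bounded.
\item[(L)] The only bounded solution in $\R^N$ is $0$.
\end{itemize}
Clearly (KO) implies (R) and (L). It even excludes all nonzero weak solutions in $\R^N$, whatever their growth.

\medskip
For $m=1$, (KO) holds for every $Q>1$, by the theorem of Keller \cite{Ke} and Osserman \cite{Os} and Kato's inequality. This is the basis of the removability theorem of Brezis and V\'eron \cite{BrV}, and of the theory of solutions without condition at infinity of Brezis \cite{Br}. These results rest on the comparison principle.

Our starting point is the work of Bidaut-V\'eron, Garc\'ia-Huidobro and Yarur \cite{BGY}, which follows \cite{BG}. They obtained Keller--Osserman estimates without comparison principle for the \emph{nonnegative} solutions of the systems
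\[
(A)\ \begin{cases}\Delta u=v^\delta,\\ \Delta v=u^\mu,\end{cases}\qquad
(M)\ \begin{cases}\phantom{-}\Delta u=v^\delta,\\ -\Delta v=u^\mu,\end{cases}\qquad\delta\mu>1,
\]
and of their quasilinear versions. In the unknowns $u,\Delta u,\dots,\Delta^{m-1}u$, problem $(E)$ is a cyclic system of $m$ equations. For $m=2$ it is $(M)$ with $\delta=1$, and for $m=3$ it is the analogue of $(A)$ with three equations. The proofs of \cite{BGY} use the sign of each component. So the question is whether the coercivity of the problem can replace both the comparison principle and the sign.

Bernis \cite{Be} proved local energy estimates for $(E)$, which give the Liouville property below the Sobolev exponent $\frac{N+2m}{N-2m}$. Regularity has been obtained up to that exponent by von Wahl \cite{vW} and Luckhaus \cite{Lu}, and under one-sided growth conditions by Grunau and Sweers \cite{GS}; see also \cite{GGS}. For $m=2$ one can go further: see Tomi \cite{To} for regularity, and D'Ambrosio and Mitidieri \cite{DM} for Liouville theorems in all dimensions. The equations with the one-signed term $|u|^Q$, studied in \cite{DLS,BGY2,KS}, are of a different nature. To our knowledge, (KO), (R) and (L) were undecided for $m\ge3$ above the Sobolev exponent.

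\medskip
The answer depends on an angle. We set
\[
\sigma=N-2m-2\gamma,
\]
so that $\sigma>0$ means $N>2m$ and $Q>\frac{N+2m}{N-2m}$. Assume
\begin{equation}\label{serrin}
\gamma<N-2m,\qquad\text{that is,}\qquad N>2m\ \text{ and }\ Q>\frac N{N-2m};
\end{equation}
this holds whenever $\sigma\ge0$. We then define
\[
a=\min(\gamma,N-2m-\gamma),\qquad a_j=a+2j,\qquad b_j=a_j+|\sigma|,
\]
\begin{equation}\label{theta}
\Theta(\tau)=\sum_{j=0}^{m-1}\Big(\arctan\frac\tau{a_j}-\arctan\frac\tau{b_j}\Big),\qquad\Theta^*=\max_{\tau\ge0}\Theta(\tau).
\end{equation}
The maximum exists, since $\Theta\ge0$ and $\Theta(\tau)\to0$ as $\tau\to\infty$. Up to its sign, $\Theta(\tau)$ is the phase shift that $(-\Delta)^m$ produces on $|x|^{-\gamma-i\tau}$.

\medskip
\textbf{Section \ref{tools}} contains the tools. The main one is a multiplier which makes the equation coercive at the invariant scale as soon as $\Theta^*<\pi$. In \textbf{Section \ref{KOsec}} we deduce the estimate.

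\begin{theorem}\label{T1}
Let $\ell\ge1$. If $\sigma\le0$, or if $\sigma>0$ and $\Theta^*<\pi$, then \emph{(KO)} holds.
\end{theorem}

We also check there that the sign condition is superfluous for $(M)$, for all $\delta\mu>1$ (Proposition \ref{two}). In \textbf{Section \ref{iso}} we prove a higher order form of the Brezis--V\'eron theorem. We write $B_r=B(0,r)$ and $B_r'=B_r\setminus\{0\}$.

\begin{theorem}\label{T2}
Let $\ell\ge1$. Assume \eqref{serrin} and $\Theta^*<\pi$. Then every weak solution of $(E)$ in $B_1'$ extends to a $C^{2m}$ solution in $B_1$.
\end{theorem}

\textbf{Section \ref{sharp}} is devoted to the converse.

\begin{theorem}\label{T3}
Assume \eqref{serrin} and one of the following conditions:
\begin{itemize}
\item[(a)] $\ell\ge2$ and $\Theta^*\ge\pi$;
\item[(b)] $\ell\ge1$, $m\ge3$ and $|\sigma|\ge64(a+4)$;
\item[(c)] $\ell\ge1$, $|\sigma|>4$ and $m\ge m_0$, where $m_0$ depends only on $a$ and $|\sigma|$.
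\end{itemize}
Then $(E)$ has a solution $u_*=|x|^{-\gamma}w(-\ln|x|)$ in $\R^N\setminus\{0\}$, with $w$ periodic and $w\not\equiv0$. If moreover $\sigma>0$, then:
\begin{itemize}
\item[(i)] $u_*$ is an unbounded weak solution in $\R^N$;
\item[(ii)] there is $g\in C^1_c(B_2)$, of class $C^\infty$ if $Q$ is an odd integer, such that the Dirichlet problem $(-\Delta)^mu+f(u)=g$, $u\in H^m_0(B_2)$, has no bounded solution;
\item[(iii)] $(E)$ has a radial solution $u\in C^{2m}(\R^N)$, $u\not\equiv0$, with $|u(x)|\le C(1+|x|)^{-\gamma}$.
\end{itemize}
\end{theorem}

In the range $\sigma\ge0$, the angle $\Theta^*$ is a continuous increasing function of $Q$, which vanishes at the Sobolev exponent. Let $Q_c=Q_c(N,m)$ be the exponent of this range for which $\Theta^*=\pi$, with $Q_c=\infty$ if there is none.

\begin{corollary}\label{C}
\emph{(i)} For $\ell\ge2$, each of \emph{(KO)}, \emph{(R)} and \emph{(L)} is equivalent to $Q<Q_c$.

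\emph{(ii)} One has $Q_c=\infty$ if $m\le2$ or $N\le2m+4$, and $Q_c>\frac{N+2m-4}{N-2m-4}$ if $N>2m+4$. For $m=3$, $Q_c=\infty$ if and only if $N\le30$.

\emph{(iii)} For $\ell=1$, the three properties hold if $Q<Q_c$. They all fail if $m\ge3$ and $N\ge2m+66\gamma+256$. They also fail if $N=2m+5$, $Q=8m+1$ and $m$ is large.
\end{corollary}

Thus, for any given $Q>1$, \emph{the scalar Keller--Osserman estimate holds in all dimensions if and only if $m\le2$}. For instance, $\Delta^3u=u^3$ has a nonzero bounded solution in $\R^N$ for $N\ge460$. The constant in (b) is crude. We do not determine the exact threshold for $\ell=1$ and a fixed $m\ge3$; it may be larger than $Q_c$.

\medskip
Several ideas come from elsewhere. Our multiplier is of Pohozaev type, and in logarithmic variables it is the one of Popov's criterion in control theory \cite{Po}. It is related to the monotonicity formulas for equations with a source term, obtained in \cite{DDWW} for $m=2$ and, under restrictions on $N$ or $Q$, in \cite{Bl,LWZ} for $m=3$. Positivity of $(-\Delta)^m$ with a power weight goes back to Maz'ya, see \cite{Ma}. Case (a) of Theorem \ref{T3} starts from an explicit solution. The real solutions of (b) and (c) are built by harmonic balance, in the spirit of \cite{BF}. Log-periodic solutions of one-dimensional Emden--Fowler equations were found by Kozlov \cite{Ko} and Astashova \cite{As}.

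\section{Main tools}\label{tools}

Unless otherwise stated, $C$ and $c$ denote positive constants depending only on $N,m,Q,\ell$. We write $\oint$ for a mean value. We recall an iteration lemma \cite[Chapter V, Lemma 3.1]{Gi}. If $E\ge0$ is bounded on $[r,r']$ and
\begin{equation}\label{iter}
E(\rho)\le\tfrac12E(\rho')+K(\rho'-\rho)^{-h}\qquad\text{for all }r\le\rho<\rho'\le r',
\end{equation}
with $K,h>0$, then $E(r)\le C(h)K(r'-r)^{-h}$.

\subsection{Integral estimates}

The following estimates are essentially those of \cite{Be}.

\begin{lemma}\label{cac}
Let $u$ be a weak solution of $(E)$ in $\Omega$. Then $u\in H^{m+1}_{loc}(\Omega)$, and for any ball $B(x_0,2r)\subset\Omega$,
\begin{align}
\int_{B(x_0,r)}|\nabla^mu|^2+|u|^{Q+1}&\le Cr^{-2m}\int_{B(x_0,2r)}|u|^2,\label{c1}\\
\int_{B(x_0,r)}|\nabla^mu|^2+|u|^{Q+1}&\le Cr^\sigma.\label{c2}
\end{align}
\end{lemma}

\begin{proof}
Take $x_0=0$. Let $z\in H^m_{loc}\cap L^{Q+1}_{loc}$ satisfy $(-\Delta)^mz+g=0$, where $g\in L^{(Q+1)/Q}_{loc}$ and $g\cdot z\ge0$. Set $E(\rho)=\int_{B_\rho}|\nabla^mz|^2+g\cdot z$. For $\rho<\rho'<2r$, we test the equation with $\eta z$, where $\eta$ is a cut-off function between $B_\rho$ and $B_{\rho'}$. By interpolation, with $L^2$ norms on $B_{\rho'}$,
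\[
E(\rho)\le C\sum_{j<m}(\rho'-\rho)^{j-m}\|\nabla^jz\|\,\|\nabla^mz\|\le\tfrac12E(\rho')+C(\rho'-\rho)^{-2m}\|z\|^2 .
\]
The iteration lemma gives
\begin{equation}\label{c3}
E(\rho)\le C(\rho'-\rho)^{-2m}\int_{B_{\rho'}}|z|^2 .
\end{equation}
Taking $z=u$ we get \eqref{c1}. By Young's inequality, the right-hand side of \eqref{c3} is then at most $\frac12E(\rho')+Cr^N(\rho'-\rho)^{-2m-2\gamma}$, and a second iteration gives \eqref{c2}. Finally, since $f$ is monotone, \eqref{c3} applies to the difference quotients of $u$. Hence $u\in H^{m+1}_{loc}$.
\end{proof}

\subsection{Pointwise estimates under a smallness condition}

Let $\Gamma$ be the fundamental solution of $(-\Delta)^m$.

\begin{lemma}\label{eps}
There is $\epsilon_0=\epsilon_0(N,m,Q,\ell)>0$ such that any weak solution in $B_1$ with $\|u\|_{L^2(B_1)}\le\epsilon_0$ satisfies $|u|\le C$ in $B_{1/4}$.
\end{lemma}

\begin{proof}
Set $\beta=\frac m{2Q}<\gamma$ and $A(x,r)=(\oint_{B(x,r)}|u|^2)^{1/2}$. Fix $\lambda\in(0,\frac14)$ such that every polyharmonic function $h$ in $B_{1/2}$ with $\int_{B_{1/2}}|h|^2\le|B_1|$ satisfies $|h|\le\frac12\lambda^{-\beta}$ in $B_{1/4}$. We claim that there is $\epsilon_1>0$ such that, for any weak solution in $B(x,r)$,
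\begin{equation}\label{dec}
r^\gamma A(x,r)\le\epsilon_1\quad\Longrightarrow\quad A(x,\lambda r)\le\lambda^{-\beta}A(x,r).
\end{equation}
By scaling we can take $B(x,r)=B_1$. Suppose that the conclusion fails for solutions $u_n$ with $A_n=A(0,1)\to0$. By \eqref{c1}, $u_n/A_n$ is bounded in $H^m(B_{1/2})$, and
\[
A_n^{-1}\int_{B_{1/2}}|u_n|^Q\le CA_n^{\frac{2Q}{Q+1}-1}\to0 .
\]
So a subsequence of $u_n/A_n$ converges in $L^2(B_{1/2})$ to a polyharmonic function. This contradicts the choice of $\lambda$, and proves the claim.

As $\beta<\gamma$, \eqref{dec} can be iterated. If $\epsilon_0$ is small, we get $A(x,r)\le Cr^{-\beta}$ for $x\in B_{1/2}$ and $r\le\frac12$. Then \eqref{c1} and H\"older's inequality give, for $r\le\frac14$,
\[
\oint_{B(x,r)}|u|^Q\le Cr^{-(2m+2\beta)\frac Q{Q+1}}=Cr^{-2m+\frac m{Q+1}} .
\]
It follows that $z=\Gamma*(\mathbf 1_{B_{1/2}}f(u))$ satisfies $|z|\le C$ in $B_{1/2}$. Indeed, if $N>2m$, then $|\Gamma(x)|\le C|x|^{2m-N}$ and we sum over dyadic annuli. If $N\le2m$, then $\Gamma\in L^{Q+1}_{loc}$ and we use \eqref{c2}. The function $u+z$ is polyharmonic in $B_{1/2}$, with $L^2$ norm at most $C$. Hence $|u+z|\le C$ in $B_{1/4}$.
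\end{proof}

\subsection{A multiplier on the cylinder}

In this subsection we assume \eqref{serrin}. Let $(r,\theta)$ be polar coordinates, $\Lambda=(-\Delta_{S^{N-1}})^{1/2}$, and
\[
u(x)=r^{-\gamma}w(t,\theta),\qquad t=-\ln r .
\]
Then $(E)$ in $B_1'$ becomes
\begin{equation}\label{cyl}
\Pc w+f(w)=0\qquad\text{in }(0,\infty)\times S^{N-1},
\end{equation}
where
\[
\Pc=\prod_{j=0}^{m-1}\big[\Lambda^2+(\gamma+2j+\partial_t)(N-2-\gamma-2j-\partial_t)\big].
\]
If $Y_k$ is a spherical harmonic of degree $k$, then
\[
-\Delta(r^{-s}Y_k)=(k+s)(k+N-2-s)r^{-s-2}Y_k .
\]
Put $\nu=1$ if $\sigma\ge0$ and $\nu=-1$ if $\sigma<0$. Reordering the factors, we find
\begin{equation}\label{symb}
\Pc(e^{i\tau t}Y_k)=P_k(\nu\tau)e^{i\tau t}Y_k,\qquad P_k(\tau)=\prod_{j=0}^{m-1}(k+a_j+i\tau)(k+b_j-i\tau).
\end{equation}
Hence $P_k=|P_k|e^{i\Theta_k}$, where
\begin{equation}\label{phase}
\Theta_k(\tau)=\sum_{j=0}^{m-1}\int_0^{|\sigma|}\frac{\tau\,dy}{(k+a_j+y)^2+\tau^2}.
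\end{equation}
In particular $\Theta_0=\Theta$, and $0\le\Theta_k(\tau)\le\Theta(\tau)$ for $\tau\ge0$: the radial mode has the largest phase.

\begin{lemma}\label{popov}
If $\Theta^*<\pi$, there is $K=K(N,m,Q)\ge0$ such that
\[
\re P_k(\tau)+K\tau\im P_k(\tau)\ge c\,(1+k^2+\tau^2)^m\qquad\text{for all }k\ge0,\ \tau\in\R .
\]
\end{lemma}

\begin{proof}
Both sides are even in $\tau$, and $|P_k(\tau)|\ge((k+a)^2+\tau^2)^m$. So it is enough to obtain $\cos\Theta_k+K\tau\sin\Theta_k\ge\frac12$ for $\tau\ge0$. This holds for any $K\ge0$ when $\Theta_k(\tau)\le\frac\pi3$. Otherwise $\frac\pi3<\Theta_k(\tau)\le\Theta^*<\pi$, so that
\[
\sin\Theta_k\ge s_0:=\min\big(\sin\tfrac\pi3,\sin\Theta^*\big)>0 .
\]
In that case we also have $\tau\ge a/m$, because $\Theta(\tau)\le m\tau/a$. Then $K=2m/(as_0)$ is suitable.
\end{proof}

For a weak solution $u$ in $B_1'$, we set
\[
\Ec(t)=\sum_{j+n\le m}\int_{S^{N-1}}|\partial_t^j\Lambda^nw(t)|^2+\int_{S^{N-1}}|w(t)|^{Q+1}.
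\]
Apply \eqref{c2} to $u_\lambda$, $\lambda=e^{1-T}$, on finitely many balls covering $\{e^{-2}\le|x|\le e^{-1}\}$, and interpolate. We obtain, with no condition on $\Theta^*$,
\begin{equation}\label{unif}
\int_T^{T+1}\Ec\,dt\le C\qquad\text{for all }T\ge1 .
\end{equation}
The key step is to turn this bound into a decay estimate.

\begin{proposition}\label{key}
Assume \eqref{serrin} and $\Theta^*<\pi$. There is $\kappa=\kappa(N,m,Q,\ell)>0$ such that any weak solution in $B_1'$ satisfies
\[
\int_T^{T+1}\Ec\,dt\le Ce^{-2\kappa T}\qquad\text{for all }T\ge2 .
\]
\end{proposition}

\begin{proof}
Let $\chi=\chi(t)\in C_c^\infty(0,\infty)$ and $\tilde\chi=\sum_{j=1}^{2m+1}|\chi^{(j)}|$. The brackets $\langle\cdot,\cdot\rangle$ denote the duality between $H^{-m}$ and $H^m$ on the cylinder. By Lemma \ref{cac}, $w\in H^{m+1}_{loc}$.

\smallskip
(i) \emph{The nonlinear term.} Let $F(w)=|w|^{Q+1}/(Q+1)$ and $D_hw=(w(\cdot+h)-w)/h$, the translation being in $t$. By convexity, $f(w)\cdot D_hw\le D_h(F(w))$ for $h>0$, and the reverse inequality holds for $h<0$. We test \eqref{cyl} with $\chi^2D_hw\in H^m\cap L^{Q+1}$ and let $h\to0^+$, then $h\to0^-$. This gives
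\[
\langle\Pc w,\chi^2w_t\rangle=\int(\chi^2)'F(w).
\]
Testing also with $\chi^2w$, we obtain
\begin{equation}\label{nl}
\langle\Pc w,\chi^2(w+\nu Kw_t)\rangle+\int\chi^2|w|^{Q+1}\le C\int|\chi|\tilde\chi\,\Ec\,dt .
\end{equation}

(ii) \emph{The linear term.} Let $z=\chi w$. We take the Fourier transform in $t$ and expand in spherical harmonics. By \eqref{symb} and Lemma \ref{popov},
\begin{equation}\label{lin}
\langle\Pc z,z+\nu Kz_t\rangle\ge c\|z\|_{H^m}^2 .
\end{equation}
The operator $\Pc$ is a linear combination of the $\partial_t^j\Lambda^{2n}$ with $j+2n\le2m$. Suppose first that $w$ is smooth. By Leibniz' rule, the difference between the brackets in \eqref{nl} and \eqref{lin} is a linear combination of integrals
\[
\int\chi^{(i_1)}\chi^{(i_2)}\,\partial_t^{j_1}\Lambda^nw\cdot\partial_t^{j_2}\Lambda^nw,
\]
with $i_1+i_2\ge1$ and $i_1+i_2+j_1+j_2+2n\le2m+1$. In particular $j_1+j_2\le2(m-n)$. Integrations by parts in $t$ preserve this form and reduce us to the case $j_1,j_2\le m-n$. So the difference is bounded by $C\int\tilde\chi(|\chi|+\tilde\chi)\Ec\,dt$. By density, this remains true for $w\in H^{m+1}_{loc}$. On the other hand,
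\[
\int\chi^2\Ec\,dt\le C\|z\|^2_{H^m}+\int\chi^2|w|^{Q+1}+C\int\tilde\chi^2\Ec\,dt .
\]
With \eqref{nl}, \eqref{lin} and Young's inequality, we deduce
\begin{equation}\label{hardy}
\int\chi^2\Ec\,dt\le C\int\tilde\chi^2\Ec\,dt .
\end{equation}

(iii) \emph{The choice of $\chi$.} Let $\eta$ be smooth, with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. For $\kappa\in(0,1]$ and $R$ large, take
\[
\chi(t)=\eta(t)\eta(R-t)\omega(t),\qquad\omega(t)=\frac1{\cosh\kappa(t-T)} .
\]
Since $|\omega^{(j)}|\le C\kappa\omega$ for $1\le j\le2m+1$, we have
\[
\tilde\chi^2\le C\kappa^2\chi^2+C\omega^2\mathbf 1_{[1,2]\cup[R-2,R-1]} .
\]
We fix $\kappa$ so small that the first term is absorbed in \eqref{hardy}. By \eqref{unif}, the contribution of $[R-2,R-1]$ tends to $0$ as $R\to\infty$, and that of $[1,2]$ is at most $Ce^{-2\kappa T}$. Thus $\int_2^\infty\omega^2\Ec\,dt\le Ce^{-2\kappa T}$, and the conclusion follows.
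\end{proof}

\section{Keller--Osserman estimates}\label{KOsec}

\subsection{The problem $(E)$}

\begin{proof}[Proof of Theorem \ref{T1}]
By translation and scaling, it suffices to bound $|u|$ near $0$ by a constant $C$, when $u$ is a weak solution in $B_1$. We claim that, for some $\kappa'>0$ depending only on $N,m,Q,\ell$,
\begin{equation}\label{small}
\int_{B_1}|u_r|^{Q+1}=r^{-\sigma}\int_{B_r}|u|^{Q+1}\le Cr^{\kappa'}\qquad\text{for }r\le e^{-2}.
\end{equation}
If $\sigma<0$, this follows from \eqref{c2} in $B_{1/2}$, with $\kappa'=-\sigma$. If $\sigma\ge0$, then \eqref{serrin} holds and $\Theta^*<\pi$; note that $\Theta^*=0$ for $\sigma=0$. Proposition \ref{key} gives
\[
\int_{B_r\setminus B_{r/e}}|u|^{Q+1}\le Cr^{\sigma+2\kappa},
\]
and \eqref{small} follows by summation, with $\kappa'=2\kappa$.

Consequently there is $r>0$, independent of $u$, such that $\|u_r\|_{L^2(B_1)}\le\epsilon_0$. By Lemma \ref{eps}, $|u|\le Cr^{-\gamma}$ in $B_{r/4}$.
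\end{proof}

\subsection{The system $(M)$}

For a cycle of two equations, one can allow two nonlinear terms. The subharmonic function used below is classical in the biharmonic case \cite{Du,To}.

\begin{proposition}\label{two}
Let $\delta,\mu>0$ and $D=\delta\mu-1>0$. Any real $C^2$ solution of
\[
\Delta u=|v|^{\delta-1}v,\qquad-\Delta v=|u|^{\mu-1}u\qquad\text{in }\Omega
\]
satisfies, with $C=C(N,\delta,\mu)$,
\[
|u(x)|\le C\,d(x,\partial\Omega)^{-2(1+\delta)/D},\qquad|v(x)|\le C\,d(x,\partial\Omega)^{-2(1+\mu)/D}.
\]
\end{proposition}

\begin{proof}
By scaling we take $\Omega=B_1$ and $x=0$. Let $H=\frac{|u|^{\mu+1}}{\mu+1}+\frac{|v|^{\delta+1}}{\delta+1}$. By convexity,
\[
\Delta H\ge|u|^{\mu-1}u\,\Delta u+|v|^{\delta-1}v\,\Delta v=0
\]
in the sense of distributions. It is thus enough to bound $E(\frac12)$, where $E(\rho)=\int_{B_\rho}|u|^{\mu+1}+|v|^{\delta+1}$. Let $\rho<\rho'\le\frac34$ and $\lambda=\rho'-\rho$, and let $\eta$ be a cut-off function between $B_\rho$ and $B_{\rho+\lambda/2}$. Then
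\[
E(\rho)\le\int\eta(v\Delta u-u\Delta v)=\int2u\nabla v\cdot\nabla\eta+uv\Delta\eta .
\]
For $s=\frac{\mu+1}\mu<\delta+1$ and small $\epsilon>0$, the interior estimates give
\[
\|\nabla v\|_{L^s(B_{\rho+\lambda/2})}\le C\epsilon\lambda\|\Delta v\|_{L^s(B_{\rho'})}+C(\epsilon\lambda)^{-1}\|v\|_{L^s(B_{\rho'})}.
\]
By H\"older's inequality, for a suitable $\epsilon$,
\[
E(\rho)\le\tfrac14E(\rho')+C\lambda^{-2}E(\rho')^{\frac1{\mu+1}+\frac1{\delta+1}}.
\]
The last exponent is less than $1$ because $D>0$. Young's inequality then leads to \eqref{iter}, which concludes the proof.
\end{proof}

\section{Behaviour near an isolated point}\label{iso}

\begin{proof}[Proof of Theorem \ref{T2}]
By Theorem \ref{T1}, $w$ is bounded for $t\ge1$. So \eqref{cyl} is a linear elliptic equation with the bounded potential $|w|^{Q-1}$. Proposition \ref{key} and the interior estimates give $|w|\le Ce^{-\kappa t}$. Hence, near $0$,
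\begin{equation}\label{beta}
|u(x)|\le C|x|^{-\beta}\qquad\text{for some }\beta\in(0,\gamma).
\end{equation}
By \eqref{serrin}, $\gamma Q=\gamma+2m<N$. Therefore $f(u)$ is integrable near $0$, and $r^{-2m}\int_{B_r}|u|\to0$ as $r\to0$. Cutting off the test functions at the origin, we see that $(E)$ holds in $\mathcal D'(B_1)$.

Thus $u+\Gamma*(\mathbf 1_{B_{1/2}}f(u))$ is polyharmonic in $B_{1/2}$. If $\beta Q>2m$, we deduce \eqref{beta} with the new exponent $\beta'=\beta Q-2m$, which satisfies $\gamma-\beta'=Q(\gamma-\beta)$. If $\beta Q=2m$, we get a logarithmic bound, hence \eqref{beta} for any positive exponent. After finitely many steps we reach $\beta Q<2m$. Then $u$ is bounded near $0$, and so it is of class $C^{2m}$.
\end{proof}

\section{Sharpness of the results}\label{sharp}

Here we assume \eqref{serrin} and write $P=P_0=|P|e^{i\Theta}$.

\subsection{Periodic solutions}

We look for periodic solutions $w=w(t)$ of \eqref{cyl} on the whole line. In case (a) of Theorem \ref{T3}, there is $\tau>0$ with $\Theta(\tau)=\pi$, so that $P(\tau)<0$. Then
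\begin{equation}\label{spiral}
w(t)=|P(\tau)|^{\frac1{Q-1}}e^{i\nu\tau t}
\end{equation}
is a solution with values in $\mathbb C\subset\R^\ell$.

For a real solution, the nonlinearity creates higher harmonics. We control them by means of
\[
S(\tau)=\sum_{n=3,5,7,\dots}n\,\frac{|P(\tau)|}{|P(n\tau)|},\qquad\frac{|P(\tau)|^2}{|P(n\tau)|^2}=\prod_{j=0}^{m-1}\frac{a_j^2+\tau^2}{a_j^2+n^2\tau^2}\cdot\frac{b_j^2+\tau^2}{b_j^2+n^2\tau^2}.
\]
Each of these factors is at most $1$ and decreases with $\tau$. In particular, $S$ is nonincreasing on $(0,\infty)$.

\begin{proposition}\label{per}
Suppose that, for some $\tau_1>0$,
\begin{equation}\label{crit}
S_1:=S(\tau_1)\le\tfrac14\qquad\text{and}\qquad\Theta(\tau_1)>\pi+\arctan(4S_1).
\end{equation}
Then \eqref{cyl} has a real periodic solution $w(t)\not\equiv0$.
\end{proposition}

\begin{proof}
For a $2\pi$-periodic function $g$, let $\hat g_n=\oint g(s)e^{-ins}\,ds$. Let $\mathcal K$ be the set of real Lipschitz functions $h$ such that
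\[
h(s+\pi)=-h(s),\qquad\hat h_1=0,\qquad\|h\|_\infty\le\tfrac15,\qquad\|h'\|_\infty\le2S_1 .
\]
It is convex, and compact for the uniform norm. For $h\in\mathcal K$, put
\[
W=\cos s+h,\qquad g=f(W),\qquad G=\oint|g|>0 .
\]
Then $\hat g_n=0$ for even $n$, and $|\hat g_n|\le G$ for all $n$.

\smallskip
(i) \emph{The first harmonic.} By H\"older's inequality,
\[
\oint gW=\oint|W|^{Q+1}\ge G\Big(\oint W^2\Big)^{1/2}\ge\frac G{\sqrt2}.
\]
Hence
\[
\re\hat g_1=\oint g\,(W-h)\ge\Big(\frac1{\sqrt2}-\frac15\Big)G\ge\frac G2 .
\]
Next, $\sin s=h'-W'$, and $\oint f(W)W'=0$ by periodicity. So
\[
|\im\hat g_1|=\Big|\oint gh'\Big|\le2S_1G .
\]
Therefore $\psi(h)=\arg\hat g_1$ is continuous on $\mathcal K$, and $|\psi(h)|\le\arctan(4S_1)\le\frac\pi4$.

\smallskip
(ii) \emph{The higher harmonics.} Choose $\tau_2>\tau_1$ with $\Theta(\tau_2)<\frac\pi2$. For $(h,\tau)\in\mathcal K\times[\tau_1,\tau_2]$, define
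\[
\mathcal H(h,\tau)(s)=-\frac{|P(\tau)|}{2|\hat g_1|}\sum_{|n|\ge3}\frac{\hat g_n}{P(n\tau)}e^{ins}.
\]
This function is real, since $P(-\tau)=\overline{P(\tau)}$, and it contains only odd harmonics. From $|\hat g_n|\le2|\hat g_1|$ we get
\[
\|\mathcal H'\|_\infty\le2S(\tau)\le2S_1,\qquad\|\mathcal H\|_\infty\le\tfrac23S_1\le\tfrac15 .
\]
So $\mathcal H$ takes its values in $\mathcal K$. It is continuous, since the series converges uniformly with respect to $(h,\tau,s)$.

\smallskip
(iii) \emph{The fixed point.} Let $\Pi$ be the nearest point projection of $\R$ onto $[\tau_1,\tau_2]$. By Schauder's theorem, the map
\[
(h,\tau)\longmapsto\big(\mathcal H(h,\tau),\ \Pi(\tau+\Theta(\tau)-\pi-\psi(h))\big)
\]
has a fixed point $(h,\tau)$. The quantity $\Theta(\tau)-\pi-\psi(h)$ is positive for $\tau=\tau_1$, by \eqref{crit}, and negative for $\tau=\tau_2$. Thus $\tau$ is not an endpoint, and $\Theta(\tau)=\pi+\psi(h)$. This means that $P(\tau)=-|P(\tau)|\,\hat g_1/|\hat g_1|$.

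Define $\lambda>0$ by $\lambda^{Q-1}=|P(\tau)|/(2|\hat g_1|)$. Since $\hat W_{\pm1}=\frac12$ and $h=\mathcal H(h,\tau)$, we obtain
\[
P(n\tau)\hat W_n+\lambda^{Q-1}\hat g_n=0\qquad\text{for all }n\in\mathbb Z .
\]
By \eqref{symb}, $w(t)=\lambda W(\nu\tau t)$ solves \eqref{cyl} in the sense of distributions, hence classically. It is not zero, because $\hat W_1=\frac12$.
\end{proof}

\begin{lemma}\label{check}
Condition \eqref{crit} holds in cases \emph{(b)} and \emph{(c)} of Theorem \ref{T3}.
\end{lemma}

\begin{proof}
(b) Take $\tau_1=8(a+4)$. For $j=0,1,2$ we have $a_j/\tau_1\le\frac18$ and $\tau_1/b_j\le\frac18$. The other terms of \eqref{theta} are nonnegative, so
\[
\Theta(\tau_1)\ge3\Big(\frac\pi2-\frac14\Big)>\pi+\frac\pi4 .
\]
Keeping only the three factors which involve $a_0,a_1,a_2$, we also get
\[
S(\tau_1)\le\Big(\frac{65}{64}\Big)^{3/2}\sum_{n=3,5,\dots}n^{-2}=\Big(\frac{65}{64}\Big)^{3/2}\Big(\frac{\pi^2}8-1\Big)<\frac14 .
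\]

(c) Fix $a$ and $|\sigma|>4$, and take $\tau_1=\epsilon m$. By \eqref{phase}, $\Theta(\tau_1)$ is a Riemann sum, and
\[
\lim_{m\to\infty}\Theta(\epsilon m)=|\sigma|\int_0^1\frac{\epsilon\,dy}{4y^2+\epsilon^2}=\frac{|\sigma|}2\arctan\frac2\epsilon .
\]
We fix $\epsilon>0$ so small that this limit exceeds $\pi$. The number $J$ of indices $j\le m-1$ with $a_j\le\epsilon m$ tends to infinity with $m$. Hence
\[
S(\epsilon m)\le\sum_{n=3,5,\dots}n\Big(\frac2{1+n^2}\Big)^{J/2}\to0,
\]
and \eqref{crit} holds for large $m$.
\end{proof}

\subsection{The Dirichlet problem and entire solutions}

\begin{proof}[Proof of Theorem \ref{T3}]
The function $w$ is given by \eqref{spiral} in case (a), and by Proposition \ref{per} and Lemma \ref{check} in the other cases. It is of class $C^{2m+1}$, and of class $C^\infty$ if $Q$ is an odd integer. Assume now that $\sigma>0$.

\smallskip
(i) We have $|\nabla^ju_*|\le C|x|^{-\gamma-j}$ for $j\le2m$, and $\gamma(Q+1)=2(\gamma+m)<N$. So $u_*\in H^m_{loc}\cap L^{Q+1}_{loc}(\R^N)$. As in Section \ref{iso}, the equation holds across the origin. Clearly $u_*$ is unbounded near $0$.

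\smallskip
(ii) Let $\chi\in C_c^\infty(B_2)$ be radial and nonnegative, with $\chi=1$ on $B_1$. Set
\[
g=(-\Delta)^m(\chi u_*)+f(\chi u_*)=[(-\Delta)^m,\chi]u_*+(\chi^Q-\chi)f(u_*).
\]
This function is radial, vanishes in $B_1$, and has the stated regularity. For $s\in[0,1]$, the problem
\[
(-\Delta)^mu+f(u)=sg,\qquad u\in H^m_0(B_2)\cap L^{Q+1}(B_2),
\]
has a solution $u^s$, obtained by minimization. The monotonicity of $f$ shows that it is unique, hence radial, and that
\begin{equation}\label{lip}
\|u^s-u^{s'}\|_{H^m(B_2)}\le C(g)|s-s'| .
\end{equation}
Thus $u^0=0$ and $u^1=\chi u_*$. Since $u^1$ is unbounded, (ii) follows.

\smallskip
(iii) Each $u^s$ is a radial weak solution of $(E)$ in $B_1$. By \eqref{unif} and the one-dimensional Sobolev inequality,
\begin{equation}\label{rad}
|u^s(x)|\le C|x|^{-\gamma}\qquad\text{for }0<|x|\le1/e .
\end{equation}
Let $M(s)=\sup_{B_{1/e}}|u^s|$ and $I=\{s\in[0,1]:M(s)<\infty\}$. The set $I$ is open in $[0,1]$. Indeed, if $s_0\in I$, then $\|(u^{s_0})_r\|_{L^2(B_1)}<\epsilon_0$ for some small $r$. By \eqref{lip} this remains true for $s$ near $s_0$, and then $s\in I$ by Lemma \ref{eps} and \eqref{rad}.

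Since $0\in I$ and $1\notin I$, the set $[0,1]\setminus I$ has a least element $s_*>0$. By \eqref{lip}, $M$ is lower semicontinuous. Hence $M(s)$ is finite for $s<s_*$ and tends to infinity as $s\uparrow s_*$.

For such $s$, let $\lambda=M(s)^{-1/\gamma}$ and $v^s=(u^s)_\lambda$. These are radial solutions of $(E)$ in the balls $B_{1/(e\lambda)}$, which exhaust $\R^N$. In these balls,
\[
\sup|v^s|=1,\qquad|v^s(y)|\le C|y|^{-\gamma}.
\]
In particular the supremum is attained in a ball independent of $s$. By the interior estimates, a subsequence converges in $C^{2m}_{loc}(\R^N)$ to a radial solution $u$ with $\max|u|=1$ and $|u(y)|\le C|y|^{-\gamma}$.
\end{proof}

\subsection{The critical exponent}

\begin{proof}[Proof of Corollary \ref{C}]
For $\sigma\ge0$ we have $a_j=\gamma+2j$ and $b_j=N-2m-\gamma+2j$. So, for $\tau>0$, $\Theta(\tau)$ is strictly decreasing in $\gamma$ and strictly increasing in $N$. This justifies the definition of $Q_c$, and shows that $Q<Q_c$ is exactly the assumption of Theorem \ref{T1}. Then (i) follows from Theorems \ref{T1} and \ref{T3}(a).

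\smallskip
(ii) Each term of \eqref{theta} is less than $\frac\pi2$, so $\Theta^*<\pi$ if $m\le2$. If $0\le\sigma\le4$, then $b_j\le a_{j+2}$, the sum telescopes, and
\[
\Theta(\tau)\le\arctan\frac\tau{a_0}+\arctan\frac\tau{a_1}<\pi .
\]
The condition $\sigma\le4$ is equivalent to $(N-2m-4)Q\le N+2m-4$, and it always holds for $N\le2m+4$.

Let now $m=3$. Consider the limit value $\gamma=0$, for which $\Theta(0^+)=\frac\pi2$ and $0<\Theta<\frac{3\pi}2$ on $(0,\infty)$. A computation gives
\[
\im P(\tau)=\begin{cases}24\,\tau\,(3\tau^4-248\tau^2+5824)&\text{if }N=30,\\ 25\,\tau\,(3\tau^4-285\tau^2+6264)&\text{if }N=31.\end{cases}
\]
The first expression is positive for all $\tau>0$, since $248^2<12\cdot5824$. Hence $\Theta<\pi$ for $N=30$. The second is negative at $\tau=7$, hence $\Theta(7)>\pi$ for $N=31$. By monotonicity and continuity, $Q_c=\infty$ for $N\le30$ and $Q_c<\infty$ for $N\ge31$.

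\smallskip
(iii) The first assertion is Theorem \ref{T1}. If $N\ge2m+66\gamma+256$, then $a=\gamma$ and $\sigma\ge64(a+4)$, so Theorem \ref{T3}(b) applies when $m\ge3$. If $N=2m+5$ and $Q=8m+1$, then $a=\gamma=\frac14$ and $\sigma=\frac92$ do not depend on $m$, and Theorem \ref{T3}(c) applies for large $m$.
\end{proof}

\end{document}
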